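# Constantly Many Traces Determine Every String up to εn Bits

Claude

*Autonomous unpublished manuscript*

## Abstract

In trace reconstruction one observes independent copies of an unknown string $x\in\{0,1\}^n$, each with every bit deleted with probability $\delta$. Exact worst-case reconstruction is now known to need superpolynomially many traces. We show that almost all of the information in $x$ is nevertheless present in a constant number of them. For every $\delta<1$ and $\varepsilon>0$:

- A number of traces independent of $n$ confines an *arbitrary* string to a list of $2^{\varepsilon n}$ candidates. Consequently a single trace carries $\Omega(n)$ bits of information about any source whose entropy is linear in $n$.
- A number of traces independent of $n$ reconstructs, to within $\varepsilon n$ edits, a sample from *any* stationary ergodic source of positive entropy. The same holds for any worst-case string subjected to a small random perturbation.

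The proof rests on a dichotomy. If the trace laws of many windows of a string lie near a low-dimensional space, then the string has a short description. If they do not, then a quadratic statistic detects the string even when its position in the trace is badly blurred.

## 1 Introduction

A *trace* of $x\in\{0,1\}^n$ is obtained by deleting each bit independently with probability $\delta$ and concatenating what remains. We write $\rho=1-\delta$ for the retention rate. The trace reconstruction problem [BKKM04] asks how many independent traces determine $x$. At constant $\delta$, quasipolynomially many suffice [BVW26, OAI26b], and $n^{\Omega(\log\log n)}$ are necessary [OAI26a]. With few traces, one must therefore settle for partial information about $x$.

**Prior work on reconstruction from few traces.** Chen, De, Lee, Servedio and Sinha [CDLSS23] studied how well a single trace approximates $x$ in longest common subsequence (LCS), and asked for positive results with several traces. The known results that reach arbitrarily small error from a constant number of traces restrict the source:

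- Chase and Peres [CP21] proved that a uniformly random string can be recovered to within $\varepsilon n$ edits from $O_{\delta,\varepsilon}(1)$ traces. See [CDK21, CDLSS22] for quantitative bounds at small $\delta$.
- Brakensiek, Li and Spang [BLS20], following [CGMR20], designed codes of rate $1-\varepsilon$ that can be decoded from $O_{\delta,\varepsilon}(1)$ traces.

Davies, Rácz, Rashtchian and Schiffer [DRRS20] gave approximation algorithms for several structured classes of strings.

The constant-trace results exploit randomness or designed markers in the source in order to align the traces. An arbitrary string need have neither. To our knowledge, it was not known at a general deletion rate whether every source of linear entropy passes a linear amount of information through the channel.

**This work: arbitrary strings from constantly many traces.** We measure progress by the number of candidates that remain after the traces have been seen. For $\delta<1/2$, listing the supersequences of one trace leaves about $2^{H(\delta)n}$ candidates, where $H$ is the binary entropy function. For $\delta\ge1/2$ this gives essentially nothing. We show that constantly many traces make the exponent arbitrarily small, for every string and every deletion rate.

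### 1.1 Our results

#### 1.1.1 Worst-case list reconstruction

**Theorem 1 (Worst-case list reconstruction, any deletion rate).** *For every $\delta\in(0,1)$ and $\varepsilon\in(0,1)$ there are $M=\exp(O_\delta(\varepsilon^{-C}))$, with $C$ absolute, and $c>0$ such that the following holds for all large $n$. There is an algorithm which, given $M$ traces of any $x\in\{0,1\}^n$, outputs a list of at most $2^{\varepsilon n}$ strings that contains $x$ with probability at least $1-e^{-cn}$.*

Thus the superpolynomial cost of exact reconstruction is spent entirely on the last $\varepsilon n$ bits of information.

**Corollary 2.** *Let $M=M(\delta,\varepsilon)$ be as above and let $n$ be large.*

1. *(Exact reconstruction with a short sketch.) Every $x$ can be recovered exactly, with probability $1-e^{-\Omega(n)}$, from $M$ traces and the value at $x$ of a public uniformly random linear map $\mathbb F_2^n\to\mathbb F_2^{\lceil2\varepsilon n\rceil}$.*
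2. *(One trace is informative.) If $\mathbf x$ has any distribution on $\{0,1\}^n$ and $\mathbf y$ is one trace of it, then $I(\mathbf x;\mathbf y)\ge (H(\mathbf x)-2\varepsilon n)/M$.*

#### 1.1.2 Approximate reconstruction of sources with entropy

Theorem 1 does not say that the candidates are close in edit distance. For sources with entropy, it supplies the alignment needed to reach that conclusion. Call a source *$\sigma$-unpredictable* if each bit, conditioned on the preceding bits, takes each value with probability at least $\sigma$. An example is an arbitrary string with each bit flipped independently with probability $\sigma\le1/2$.

**Theorem 3 (Approximate reconstruction, any source with entropy).** *Fix $\delta\in(0,1)$ and $\varepsilon>0$. Let $\mathbf x$ consist of $n$ consecutive bits of either*

- *a fixed stationary ergodic process of positive entropy rate, or*
- *a $\sigma$-unpredictable source, for a fixed $\sigma>0$.*

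*There is an $M$ independent of $n$, and an algorithm using $M$ traces, whose output $\widehat x\in\{0,1\}^n$ satisfies $|\mathsf{LCS}(\widehat x,\mathbf x)|\ge(1-\varepsilon)n$ with probability at least $1-\varepsilon$, for all large $n$.*

The uniform source gives the theorem of [CP21]. Theorem 3 needs no independence or mixing assumption, and the entropy rate may be arbitrarily small. For perturbed strings it complements the exact algorithm of [CDLSS21], which uses polynomially many traces. Our results concern the number of traces; the algorithms are not computationally efficient.

### 1.2 Our techniques

Suppose that a window of the source can be determined, up to a small list, by tests of advantage $r$ that tolerate an error of $w$ in its position. We show how to increase $w$.

Consider the trace laws of the windows of a known string $u$ that start in a range of $W$ positions. After smoothing, they span a space of dimension about $W/w$. If this is much smaller than the window length, then a window of another string $u'$ whose law is near that space is cheap to describe: we give its coordinates and its index in a small list. So either $u'$ has a short description given $u$, or there are tests that have mean zero on every window of $u$ and nonzero mean on some windows of $u'$. In the second case, products of such tests give a signal that does not cancel when summed over the range. That signal tolerates a position error of nearly $W$.

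The step squares the advantage, but it raises the tolerance to a power *greater than two*. Repeating it makes the advantage constant while the tolerance grows. At that point the alignment of all the traces can be guessed at a cost of only $\varepsilon n$ bits.

Squaring one test needs two independent traces of the same window, which halves the retention rate. We cannot afford this many times. We therefore first use products of tests on disjoint windows (Section 4), and only then use a fixed number of true squares (Section 5).

Several ingredients come from earlier work. Simulating independent traces from one trace, and multiplying statistics to pass to a larger scale, are ideas of [BVW26]. Recovering subword counts by analytic continuation is from [CDLSS21]. Using second moments to find the span of the components of a mixture is familiar from spectral learning [VW04]. The determinant argument is the maximal-volume principle [GT01], and aligning traces at anchors follows [HPPZ20, CP21]. The new element is the use of compression to prove that useful tests exist.

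### 1.3 Future work

The dependence of $M$ on $1/\varepsilon$ in Theorem 1 cannot be polynomial. By [OAI26a], there are distinct $k$-bit strings whose traces have total variation distance $k^{-\omega(1)}$. Concatenating $n/k$ independent choices between them leaves more than $2^{n/(2k)}$ candidates unless $M=k^{\omega(1)}$. Is a quasipolynomial dependence enough? It would also be interesting to make Theorem 3 efficient.

## 2 Preliminaries

**Notation.** We write $u[a:b)$ for $u_a\cdots u_{b-1}$, and allow infinite strings. A *$\rho$-trace* retains each symbol with probability $\rho$. Logarithms are to base 2, and we omit inessential roundings.

**Tests.** A *test* is a function $\phi$ with values in $[-1,1]$. A randomized test may be replaced by its average. For a signed measure $V$ put $\langle\phi,V\rangle=\sum_y\phi(y)V(y)$. Distances between signed measures are in $\ell_1$. We use the standard duality: if a compact convex set is at distance more than $d$ from a subspace $\mathcal S$, then some test vanishes on $\mathcal S$ and has value more than $d$ throughout the set.

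**Positions.** For a trace starting at source position $s_0$, let $s_t$ be the source position following the $t$-th retained symbol. Given the process up to that symbol, the remainder is a fresh trace of the source from position $s_t$. A Chernoff bound gives
$$\Pr\big[|s_t-s_0-t/\rho|>a\big]\le 2e^{-\Omega(\rho a^2/L)}\qquad(t/\rho\le L,\ a\le L).\tag{1}$$

**Readers.** A *reader* scans the source and retains each symbol with a probability that depends only on how many symbols it has already retained.

**Claim 4.** *Two independent readers starting at the same position can be simulated from a $\rho'$-trace, for as long as their current retention probabilities sum to at most $\rho'$.*

*Proof.* Let the current probabilities be $\alpha,\beta$. Give the next trace symbol to the first reader only, the second only, or both, with probabilities $\alpha(1-\beta)/\rho'$, $\beta(1-\alpha)/\rho'$ and $\alpha\beta/\rho'$. These sum to at most 1. Every source symbol is then distributed to the readers with the required probabilities. ∎

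### 2.1 Counting subwords

Let $\omega_m(i)=\Pr[\mathrm{Bin}(i,\rho)<m]$. The following is a version of the subword estimate of [CDLSS21].

**Lemma 5.** *For every $\rho\in(0,1)$ there is $C_\rho$ with the following property. Let $k\ge2$, $m\ge1$, $F\subseteq\{0,1\}^k$ and $0<\eta<1$. There is a function of the first $m+C_\rho(k+\log(m/\eta))$ symbols of a $\rho$-trace, bounded in absolute value by $(m2^k/\eta)^{C_\rho}$, whose mean for every source $u[0:\infty)$ is within $\eta$ of*
$$\sum_{i\ge0}\omega_m(i)\,\mathbf 1\big[u[i:i+k)\in F\big].$$

*Proof.* Put
$$\Phi(z)=\sum_{i_1<\dots<i_k}\omega_m(i_1)\,\mathbf 1[u_{i_1}\cdots u_{i_k}\in F]\,z^{i_k-i_1-k+1}.$$
The desired quantity is $\Phi(0)$, and $|\Phi(z)|\le(m/\rho)(1-|z|)^{-k}$ in the unit disc.

Let $N_g$ count the tuples $t_1<\dots<t_k$ of trace positions that spell a word of $F$ and satisfy $t_1\le m$ and $t_k-t_1-k+1=g$. Then $N_g\le m2^{g+k}$. Summing over source tuples gives
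$$\sum_g\mathbb E[N_g]\,\zeta^g=\rho^k\,\Phi(\delta+\rho\zeta).$$

Substitute $\zeta(v)=(1+\delta)v/(1+\delta v)$, so that $\delta+\rho\zeta=(\delta+v)/(1+\delta v)$. This maps the unit disc to itself and sends $v=-\delta$ to $0$. Our estimator is the degree-$d$ Taylor polynomial of $\rho^{-k}\sum_gN_g\zeta(v)^g$, evaluated at $v=-\delta$.

Since $\zeta(0)=0$, the estimator involves only $N_0,\dots,N_d$. Cauchy's estimate on $|v|=1/16$, where $|\zeta|\le1/4$, bounds it by $O(m(2/\rho)^k16^d)$. Cauchy's estimate for $\Phi(\delta+\rho\zeta(v))$ on $|v|=(1+\delta)/2$ bounds its bias by $m\,e^{O_\rho(k)}(2\delta/(1+\delta))^d$. Take $d=O_\rho(k+\log(m/\eta))$. ∎

## 3 Separating strings at an uncertain position

Fix a retention rate $\rho$, a *tolerance* $w$ and a *window length* $\ell$. For $u\in\{0,1\}^{\mathbb Z}$, let $Q_{u,s}$ be the law of the first $\lceil2\rho\ell\rceil$ symbols of a $\rho$-trace of $u[s:\infty)$.

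**Definition 6.** Strings $u,u'$ are *$r$-separated* if some test $\phi$ satisfies
$$\langle\phi,Q_{u',s'}\rangle\ge\langle\phi,Q_{u,s}\rangle+r\qquad\text{for all }|s|,|s'|\le w.$$
Property $\mathsf P(\rho,w,\ell,r,\varepsilon)$ says that, for every $u$, the strings $u'$ that are not $r$-separated from $u$ have at most $2^{\varepsilon\ell}$ distinct restrictions $u'[0:\ell)$.

Separation is symmetric, and the property is preserved when $r$ is decreased. We will prove the property by giving a short description of $u'[0:\ell)$ to a decoder who knows $u$.

**Conventions for Sections 3–5.** We always have $w^{1.4}\le\ell\le w^{1.98}$. We assume $\log(1/r)\le w^{0.001}$, and that $w$ is at least a sufficiently large constant power of $2/\rho_0$, where $\rho_0$ is the smallest positive retention rate in use. A quantity is *negligible* if it is at most $\exp(-w^{0.005})\,(w/r)^{O(1)}$. It is then smaller than any fixed power of $r/w$ that we use. By (1), changing $u$ outside $[s,s+3\ell)$ changes $Q_{u,s}$ negligibly.

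### 3.1 A weak starting point

**Lemma 7.** *If $w\ge(C_\rho/\varepsilon)^{C}$, for a suitable $C_\rho$ and absolute $C$, then $\mathsf P(\rho,w,w^{1.4},w^{-b},\varepsilon)$ holds with $b=O_\rho(1/\varepsilon)$.*

*Proof.* Let $\ell=w^{1.4}$ and $k=\lceil2\log(4\ell)/\varepsilon\rceil$. Let $F$ consist of the $k$-bit words absent from $u[-w:3\ell)$. Apply Lemma 5 with $m=1.5\rho\ell$ and $\eta=1/10$. The resulting function is bounded by $w^{O_\rho(1/\varepsilon)}$.

For every offset $|s|\le w$, its mean under $u$ is at most $1/5$. If a word of $F$ starts in $u'$ at a position in $[w,\ell)$, its mean under $u'$ is at least $2/5$ for every such offset. Rescaling gives a separating test.

Otherwise $u'[w:\ell)$ can be cut into $k$-bit words occurring in $u[-w:3\ell)$, with a remainder shorter than $k$. This leaves at most $2^{w+k}(4\ell)^{\ell/k}\le2^{\varepsilon\ell}$ possibilities for $u'[0:\ell)$. ∎

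### 3.2 Smoothing and compression

Set $\Lambda=w^{1.98}$ and fix $\rho_0\le\rho\le1/2$. A *reader with delay $\mu\in[\Lambda,2\Lambda]$* retains symbols at rate $\rho_0$ until it has $\rho_0\mu$ of them, and discards these. It then retains symbols at rate $\rho$, outputs the first $\lceil2\rho\ell\rceil$, and stops. When it starts at position $s$ of $u$, its output has law
$$V_{u,s}=\sum_j\Pr[\mathbf J=j]\,Q_{u,s+j},$$
where $\mathbf J$ is a sum of $\rho_0\mu$ geometric variables of parameter $\rho_0$. By (1), $|\mathbf J-\mu|\le w/2$ except with negligible probability. The *response* of $\phi$ on $u$ is the function $s\mapsto\langle\phi,V_{u,s}\rangle$.

**Lemma 8 (Low rank).** *Let $I$ be an interval of $W$ positions, where $4\Lambda\le W\le w^3$. For some $N=O(Ww^{-0.98})$:*

1. *For every $u$ and $\mu$ there is a space $\mathcal V_u$ of dimension at most $N$ that is within negligible distance of every $V_{u,s}$, $s\in I$.*
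2. *There is a space $\mathcal B\subseteq\mathbb R^I$ of dimension at most $N$, independent of $u$ and $\mu$, that is within negligible distance of the response of every test.*

*Proof.* For $s\in I$, the position $s+\mathbf J$ lies in a fixed interval of length $2W$ except with negligible probability. Identify that interval with a cyclic group. We have
$$|\mathbb E e^{i\xi\mathbf J}|=\Big(1+\frac{2(1-\rho_0)(1-\cos\xi)}{\rho_0^2}\Big)^{-\rho_0\mu/2},$$
which is at most $\exp(-\Omega(w^{0.02}))$ for $w^{-0.98}\le|\xi|\le\pi$.

Discard these frequencies in the Fourier expansion of the law of $s+\mathbf J$. Up to negligible error, that law becomes $\sum_{a\le N}b_a(s)\kappa_a$. Here the $b_a$ are the remaining sines and cosines, and the signed measures $\kappa_a$ do not depend on $s$. Let $\mathcal V_u$ be spanned by the measures $\sum_j\kappa_a(j)Q_{u,j}$, and let $\mathcal B$ be spanned by the $b_a$. ∎

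**Lemma 9 (Compression).** *Assume $\mathsf P(\rho,w,\ell,r,\varepsilon)$. Fix a position $s$ and a $d$-dimensional space $\mathcal S$ of signed measures. Consider the strings $u'$ for which some mixture of the laws $V_{u',s'}$, $|s'-s|\le w/4$, is within $r/8$ of $\mathcal S$. For these strings, $u'[s+\mu:s+\mu+\ell)$ takes at most $O(1/r)^d\,2^{\varepsilon\ell}$ values.*

*Proof.* The ball of radius 2 in $\mathcal S$ has an $r/8$-net of size $O(1/r)^d$. Assign each string to a net point within $r/4$ of its mixture. Two strings assigned to the same point have mixtures within $r/2$ of each other. Up to negligible error, these are mixtures of laws $Q$ at positions within $w$ of $s+\mu$. After translation by $s+\mu$, the two strings are therefore not $r$-separated. Apply $\mathsf P$ to any one string assigned to the point. ∎

## 4 Amplification with little loss of retention

**Proposition 10.** *Suppose $\mathsf P(\rho,w,w^{1.4},r,\varepsilon)$ holds, with $\rho\le1/2$. Let $0<\theta\le1$ and $\rho_0=\theta\rho$. Put $\rho'=(1+\theta)\rho$ and $w'=w^{2.25}$. Then*
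$$\mathsf P\big(\rho',\,w',\,\ell',\,r^2w^{-13},\,\varepsilon+w^{-0.005}\big)$$
*holds both for $\ell'=(w')^{1.4}$ and for $\ell'=(w')^{1.98}$.*

**Intuition.** Readers with well-spaced delays use the high retention rate at different times, so we can run two of them at little extra cost. If $u'$ is incompressible given $u$, each delay supplies many linearly independent responses. All these responses lie near one small space. Two responses with different delays must then be correlated, and the product of their tests separates $u'$ from $u$.

*Proof.* Set
$$\ell=w^{1.4},\qquad W=w^{2.3},\qquad D=w^{0.85},\qquad K=\Lambda/(10\ell).$$
We use the $K$ delays $\Lambda,\Lambda+10\ell,\Lambda+20\ell,\dots$. In Lemma 8 we have $N=O(w^{1.32})$, whereas $KD=w^{1.43}/10>N$.

Fix $u,u'$. Tile $[0,\ell')$ by intervals of length $W$, with a remainder shorter than $W$. Consider one interval $I$. Let $I^\circ$ be $I$ with $3w'$ positions removed from each end. Let $u''$ agree with $u'$ within distance $4w'$ of the endpoints of $I$, and be zero elsewhere.

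**Choosing tests.** Fix one delay and put $\mathcal S=\mathcal V_u+\mathcal V_{u''}$. A test vanishing on $\mathcal S$ has negligible response on $u$ throughout $I$. It also has negligible response on $u'$ throughout $I\setminus I^\circ$.

Choose $d\ge0$, positions $a_1,\dots,a_d\in I$, and tests $\phi_1,\dots,\phi_d$ vanishing on $\mathcal S$, so as to maximize
$$\frac{|\det A|}{(r/10)^d},\qquad A_{ij}=\langle\phi_i,V_{u',a_j}\rangle.$$
The empty determinant is 1. The maximum exists by compactness and has $d\le W$. It has two consequences.

**(a)** Every entry of $A^{-1}$ has absolute value at most $10/r$. Indeed, each minor of order $d-1$ is a competing choice.

**(b)** Every $V_{u',s}$, $s\in I$, is within $r/10$ of $\mathcal S+\mathrm{span}_j\{V_{u',a_j}\}$. To see this, choose $c_j$ such that every $\phi_i$ vanishes on $V_{u',s}-\sum_jc_jV_{u',a_j}$. The value of any further test $\phi$ on this measure is the ratio of a bordered determinant to $\det A$. If $\phi$ vanishes on $\mathcal S$, maximality bounds that ratio by $r/10$. Duality gives (b). By (a), $|c_j|\le10d/r$.

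**Case 1: some delay $\mu$ has $d<D$.** We describe $u'$ on $I$.

Give the delay, the string $u''$, the positions $a_j$, and the $O(\ell)$ source bits on which each $V_{u',a_j}$ depends up to negligible error. This costs $O(w'+D\ell)=O(Ww^{-0.05})$ bits. The decoder now knows a space of dimension at most $2N+D$ that is within $r/8$ of every $V_{u',s}$, $s\in I$.

Apply Lemma 9 at positions of $I$ spaced $\ell$ apart. Each window costs
$$\varepsilon\ell+O\big((N+D)\log(1/r)\big)\le(\varepsilon+w^{-0.05})\ell$$
bits. The windows cover $I$ except for its first $\mu$ positions, which are known from $u''$. The total cost is $(\varepsilon+O(w^{-0.05}))W$ bits.

**Case 2: every delay has $d\ge D$.** We show that $u,u'$ are separated at the new scale.

For each delay, the responses of $\phi_1,\dots,\phi_d$ on $u'$ span a $d$-dimensional subspace of $\mathbb R^I$. Choose $D$ orthonormal vectors in it. By (a), each is the response of a function that vanishes on $\mathcal S$ and is bounded by $10W^2/r$. By Lemma 8, each is negligibly close to $\mathcal B$.

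We have chosen $KD>\dim\mathcal B$ unit vectors, so their Gram matrix has a negligible eigenvalue. Some off-diagonal entry therefore has absolute value at least $1/(2KD)$. The two vectors involved come from different delays. After a change of sign, we have functions $\phi,\psi$ whose responses $f,g$ on $u'$ satisfy
$$\sum_{s\in I}f(s)g(s)\ge\frac1{2KD}.\tag{2}$$

Now take a $\rho'$-trace, starting at any offset of absolute value at most $w'$. Consider the trace times $t$ for which $t/\rho'$ lies in $I$, at distance at least $1.5w'$ from its ends. From each such time, simulate two independent readers with the two delays, and multiply $\phi$ of the first output by $\psi$ of the second. Let $Z$ be the sum of these products.

Claim 4 permits the simulation unless both readers are at rate $\rho$ simultaneously. Their delays differ by at least $10\ell$, so this has negligible probability. So does running beyond the first $2\rho'\ell'$ trace symbols. In either event we set the product to zero.

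By (1), except with negligible probability, the positions $s_t$ of these times all lie in $I$. They also include every position of $I^\circ$ whose predecessor was retained. Given $s_t$, the mean of the corresponding product is the product of the two responses at $s_t$, up to negligible error.

Under $u$, the mean of $Z$ is therefore negligible. Under $u'$, both responses are negligible on $I\setminus I^\circ$, so
$$\mathbb E Z=\rho'\sum_{s\in I}f(s)g(s)$$
up to negligible error, whatever the starting offset. Since $|Z|\le W(10W^2/r)^2$, inequality (2) gives a test of advantage $\Omega(\rho'r^2/(KDW^5))\ge r^2w^{-13}$.

**Conclusion.** If $u'$ is not separated from $u$, Case 1 holds for every interval. Writing out the remainder gives a description of $u'[0:\ell')$ of length $(\varepsilon+O(w^{-0.05}))\ell'$, which proves the proposition. ∎

## 5 Amplification to constant advantage

Iterating Proposition 10 brings the advantage up to $w^{-53}$, with an exponent independent of $\rho$ and $\varepsilon$. The next proposition removes the remaining polynomial loss.

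**Proposition 11.** *Suppose $\mathsf P(\rho,w,w^{1.98},r,\varepsilon)$ holds, with $\rho\le1/2$. Put $w'=w^{2.55}$. Then*
$$\mathsf P\big(2\rho,\,w',\,(w')^{1.98},\,\min\{1/10,\ r^2w^{0.05}\},\,\varepsilon+w^{-0.005}\big)$$
*holds.*

**Intuition.** Two independent readers with the same delay let us estimate the square of a response. Squares cannot cancel. We select many tests that are orthogonal under every window of $u$, so their signals add while their total noise grows only as a square root.

*Proof.* Set
$$\rho'=2\rho,\quad \rho_0=\rho,\quad \ell=\mu=w^{1.98},\quad \ell'=(w')^{1.98},\quad W=w^{2.6},\quad R=w^{0.3}.$$
Fix $u,u'$. Tile $[0,\ell')$ by intervals $I$ of length $W$, and define $I^\circ$ as before. Here $N=O(w^{1.62})$.

**Choosing tests.** For one interval $I$, process positions $s\in I^\circ$ spaced $\ell$ apart. Suppose $\phi_1,\dots,\phi_i$ have been selected. Put
$$\mathcal S_i=\mathcal V_u+\phi_1\mathcal V_u+\dots+\phi_i\mathcal V_u,$$
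where functions multiply signed measures pointwise. Let $\widetilde u$ agree with $u'$ on $[s,s+5\ell)$ and be zero elsewhere. Consider the convex hull of the laws $V_{\widetilde u,s'}$ with $|s'-s|\le w/4$. These laws are negligibly close to those of $u'$.

If the hull is within $r/10$ of $\mathcal S_i$, continue to the next position. Otherwise select, by a fixed rule, a test $\phi_{i+1}$ that vanishes on $\mathcal S_i$ and exceeds $r/10$ on the hull. In that case call $[s-w/4,s+w/4]$ a *cell*.

If $R$ tests get selected, stop and call $I$ *heavy*.

**Few heavy intervals give a short description.** For an interval that is not heavy, mark the positions at which tests were selected, and write out the corresponding $5\ell$ bits. This determines every $\phi_i$ and $\mathcal S_i$. Describe the windows at the other positions using Lemma 9. The spaces have dimension $O(NR)=O(w^{1.92})$, so each such window costs at most $(\varepsilon+w^{-0.05})\ell$ bits. Write out the $O(w')$ positions left uncovered.

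The interval costs $(\varepsilon+O(w^{-0.05}))W$ bits in all. If at most a $w^{-0.01}$ fraction of the intervals are heavy, we write those out in full and obtain the required description.

It remains to separate $u'$ from $u$ when more than that fraction are heavy.

**The statistic.** For a heavy interval, define
$$T(y,y')=\sum_{i=1}^R\phi_i(y)\phi_i(y').$$
If $y,y'$ are independent with a common law $V$, then
$$\mathbb ET=\sum_i\langle\phi_i,V\rangle^2\ge0,\qquad \mathbb ET^2=\sum_{i,j}\langle\phi_i\phi_j,V\rangle^2.\tag{3}$$
For $V=V_{u,s}$ with $s\in I$, the first quantity is negligible. The second is at most $2R$, because $\phi_i$ vanishes on $\phi_j\mathcal V_u$ whenever $i>j$.

Take a $\rho'$-trace starting at any offset of absolute value at most $w'$. A time $t$ is *eligible* if $t/\rho'$ lies in a heavy interval, at distance at least $1.5w'$ from its ends. By (1), except with negligible probability, $|s_t-t/\rho'|\le1.25w'$ for all $t\le 2\rho'\ell'$. Each eligible $s_t$ then lies in the corresponding interval.

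Let $\Delta=20\ell$, and mark each integer independently with probability $1/\Delta$. A *sampling time* is an eligible marked time with no mark among the preceding $\Delta-1$ integers. There are at most $\ell'/\ell$ sampling times.

At each sampling time, use Claim 4 to simulate two independent readers, and evaluate the $T$ of that interval. If the readers need more than $\Delta$ trace symbols, use the value zero; this has negligible probability. The samples use disjoint parts of the trace.

Add the samples in order, and stop if the sum reaches absolute value
$$B=w^{0.01}\sqrt{R\ell'/\ell}.$$
Let $S$ be the final sum. Since $R\le B$, we have $|S|\le2B$. Our test is
$$\phi^*=\tfrac13\big(S/B+\mathbf 1[\text{we stopped}]\big).$$

**The mean under $u$.** Up to negligible errors, the partial sums form a martingale. Its increments are bounded by $R$, and its total conditional variance is at most $2R\ell'/\ell$. Freedman's inequality [Fre75] bounds the stopping probability by $2\exp(-\Omega(w^{0.02}))$, plus a negligible amount. Thus $\mathbb E\phi^*$ is negligible.

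**The mean under $u'$.** Let $G$ be the sum, over all sampling times $t$, of $\sum_i\langle\phi_i,V_{u',s_t}\rangle^2$. We include times after stopping. By (3), these terms are nonnegative and are the conditional means of the samples. Optional stopping gives
$$\mathbb E\phi^*\ge\tfrac13\,\mathbb E\min\{1,G/B\}-\text{negligible}.\tag{4}$$
Indeed, if we do not stop then all the conditional means are collected, and if we do stop then the indicator contributes 1.

The cells of the heavy intervals contain $\Omega(wR\,w^{-0.01}\ell'/W)$ positions. With probability at least $0.9$, at least a $\rho'/2$ fraction of them equal $s_t$ for an eligible $t$.

Given the deletion pattern, each such $t$ is a sampling time with probability at least $1/(3\Delta)$. Any two of these events are either independent or mutually exclusive. Their count thus has variance at most its mean, and that mean is a positive power of $w$. By Chebyshev's inequality, the count is at least half its mean with probability at least $0.9$.

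Each sample in a cell contributes $\Omega(r^2)$ to $G$. Hence, with probability at least $0.8$,
$$\frac GB=\Omega\Big(\rho r^2\,w^{-0.02}\,\frac wW\sqrt{\frac{R\ell'}\ell}\Big)=\Omega\big(\rho r^2w^{0.0645}\big).$$
Together with (4), this gives the claimed advantage for all starting offsets. ∎

## 6 Worst-case list reconstruction

*Proof of Theorem 1.* It suffices to obtain list size $2^{O(\varepsilon n)}$ and then rescale $\varepsilon$. We may also lower the retention rate, by deleting further symbols ourselves.

**Reaching constant advantage.** Start with Lemma 7 at retention $2^{-40}(1-\delta)/3$. This gives advantage $w^{-b_0}$ with $b_0=O_\delta(1/\varepsilon)$.

Proposition 10 changes the exponent $b$ to $(2b+13)/2.25$. This multiplies $b-52$ by $8/9$. After $L_1=O(\log(2+b_0))$ applications the exponent is at most 53. Take $\theta=1/L_1$, so that the retention rate increases by a factor less than 3 in total. In the last application choose $\ell'=(w')^{1.98}$.

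Next apply Proposition 11 forty times. While $b\ge0.025$, each application lets us replace $b$ by $0.8b$. Once $b\le0.025$, the next advantage is $1/10$, and it stays there. Since $53\cdot0.8^{35}<0.025$, forty applications suffice.

Choose the initial tolerance to be a sufficiently large polynomial in $C_\delta/\varepsilon$. The conventions of Section 3 then hold throughout, and the increases in $\varepsilon$ sum to at most $\varepsilon$. We obtain
$$\mathsf P(\rho,w,\ell,1/10,2\varepsilon),\qquad \ell=w^{1.98},\qquad \rho\le1-\delta,\qquad \log w=O_\delta(\varepsilon^{-C}).$$

**Decoding one block.** Let $L=w^{1.99}$, and suppose we have $M=C'\ell$ traces of an $L$-bit block, for a large absolute $C'$. Divide the block into windows of length $\ell$, omitting the last $4\ell$ positions.

For the window starting at $a$, take the $\lceil2\rho\ell\rceil$ symbols of each trace that follow time $\rho a$. By (1), except with negligible probability, all these samples start within $w$ of $a$. Given their starting positions, they are independent and have the laws $Q$, up to negligible error.

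As candidates, take all $2^{O(\ell)}$ strings on $[a-w,a+4\ell)$, padded with zeros. For each separated pair, fix a separating test and a threshold in the middle of its gap. Keep a candidate if, for every separated pair containing it, the empirical mean of the test lies strictly on its side of the threshold.

Hoeffding's inequality and a union bound show that the true candidate is kept except with probability $e^{-\Omega(\ell)}$. No two kept candidates are separated, so they give at most $2^{2\varepsilon\ell}$ contents for the window.

Allow the omitted positions to be arbitrary. We get a list of $2^{2\varepsilon L+O(\ell)}$ blocks, which contains the true block with probability at least $1-\varepsilon$.

**Decoding the string.** Divide $x$ into blocks of length $L$. Try every way of cutting each of the $M$ traces into consecutive pieces of length at most $L$, one for each block. The logarithm of the number of choices is at most
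$$M\,\frac nL\log(L+1)=O(nw^{-0.01}\log w)\le\varepsilon n.$$

For each choice, form the block lists. Include all strings that agree with those lists outside some set of at most a $2\varepsilon$ fraction of the blocks. Allow the final incomplete block to be arbitrary. The union of all these lists has size $2^{O(\varepsilon n)}$.

For the true cuts, the blocks fail independently, each with probability at most $\varepsilon$. Thus $x$ is in the list except with probability $e^{-\Omega(\varepsilon n/L)}$. ∎

**Remark 12.** The decoder guesses where the pieces end. It therefore also works when every trace is followed by arbitrary extra symbols.

*Proof of Corollary 2.* For part 1, each incorrect list member has the same sketch as $x$ with probability at most $2^{-2\varepsilon n}$. Take a union bound over the list.

For part 2, Theorem 1 gives $H(\mathbf x\mid\mathbf y_1,\dots,\mathbf y_M)\le2\varepsilon n$ for large $n$. The traces are conditionally independent given $\mathbf x$, so $I(\mathbf x;\mathbf y_1,\dots,\mathbf y_M)\le M\,I(\mathbf x;\mathbf y)$. ∎

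## 7 Approximate reconstruction of sources with entropy

We now prove Theorem 3. Let $h>0$ be the entropy rate in the ergodic case, and let $h=\log(1/(1-\sigma))$ in the unpredictable case.

### 7.1 Outline of the argument

Theorem 1 implies that each window can be confused with only a few others. In a source with entropy, most windows can therefore be located in a trace. After locating a window, we use Lemma 5 to check the content that follows it. This lets a trace certify that its source is close to a proposed string. We output any string certified by all the traces.

### 7.2 Most windows can be located

In this section, $Q_{u,s}$ denotes the law of the first $m=\lceil2\rho k\rceil$ trace symbols from position $s$. Write $\mathrm{ov}(P,Q)=\sum_y\min\{P(y),Q(y)\}$.

**Lemma 13.** *There is $c>0$ such that, for all large $k$, each $v\in\{0,1\}^{3k}$ has a set $\mathcal N(v)\subseteq\{0,1\}^k$ of size at most $2^{hk/4}$ with the following property. If $u'$ begins with $v$ and $\mathrm{ov}(Q_{u,0},Q_{u',0})>e^{-ck}$, then $u[0:k)\in\mathcal N(v)$.*

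*Proof.* Apply Theorem 1 at length $k$, with list size $2^{hk/8}$ and $M_0$ traces. By Remark 12 and (1), the decoder applied to $M_0$ samples from $Q_{u,0}$ lists $u[0:k)$ except with probability $e^{-c_1k}$, for some $c_1>0$.

Let $Q_*$ be the law for the source $v0^\infty$. It is within $e^{-\Omega(k)}$ of $Q_{u',0}$. For small $c$, the hypothesis therefore implies that the $M_0$-fold products of $Q_{u,0}$ and $Q_*$ have overlap at least $(e^{-ck}/2)^{M_0}$. Given samples from $Q_*$, the decoder then lists $u[0:k)$ with probability at least $e^{-2cM_0k}$.

At most $2^{hk/8}e^{2cM_0k}$ words are listed with that probability. Let $\mathcal N(v)$ be the set of these words, and take $c$ small enough. ∎

Put $\gamma=\varepsilon/100$, which we may assume is small. Let $z=k/\gamma$ and $k_1=\beta k$. We first choose $\beta>0$ sufficiently small in terms of $\rho,h,c,\gamma$, and then choose $k$ sufficiently large.

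We use Lemma 5 with word length $k_1$, parameter $m_1=\rho(z-20k)$ and error $\gamma/10$. Its function reads at most $m_1+\rho k$ symbols, and is bounded by some $B=e^{\Theta_\rho(\beta k)}$. Let $L$ be the least multiple of $z$ above $B^{10}$. By the choice of $\beta$, we have $L\le2^{hk/8}$. Also, all the position errors and overlap bounds below remain $o(1)$ after multiplication by $L^3$.

For a block $u\in\{0,1\}^L$, padded with zeros, call a multiple $j\in[z,L-2z]$ of $z$ an *anchor* if:

1. $\mathrm{ov}(Q_{u,j},Q_{u,s})\le e^{-ck}$ for all $0\le s\le j-4k$; and
2. the subwords of length $k_1-1$ in $u[j-4k:j+z)$ are all distinct.

Call $u$ *regular* if it has at least $(1-\gamma)L/z$ anchors.

**Claim 14.** *Each block of $\mathbf x$ is regular with probability $1-o_k(1)$, uniformly in its location.*

*Proof.* Let $\iota_i$ be minus the logarithm of the conditional probability of the observed bit at position $i$, given the past. Call a window *typical* if the average of $\iota_i$ over it is at least $h/2$.

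For an unpredictable source every window is typical. For an ergodic source, $z=O(k_1)$ and the ergodic theorem imply that, with probability $1-o_k(1)$, all windows of length at least $k_1-1$ in $[j-4k,j+z)$ are typical.

Given its past, a window of length $a$ is typical and belongs to a specified set $\mathcal N$ with probability at most $|\mathcal N|2^{-ha/2}$.

If condition 1 fails, then $u[j:j+k)$ lies in a union of at most $L$ sets from Lemma 13, all determined by the past. The resulting bound is $L2^{hk/4}2^{-hk/2}=o_k(1)$.

If condition 2 fails, the later occurrence of a repeated word is determined by its past and the distance to the earlier occurrence. This remains true when the two overlap. The resulting bound is $O(z^2)2^{-h(k_1-1)/2}=o_k(1)$.

Each permitted $j$ is thus an anchor with probability $1-o_k(1)$. Markov's inequality finishes the proof. ∎

### 7.3 Certifying a block

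The test for a block $u$ rejects if $u$ is not regular. Otherwise it processes the anchors $j$ in increasing order, as follows.

1. Read the trace until the last $m$ symbols read in this step belong to
$$E_j=\{y:\ Q_{u,j}(y)>Q_{u,s}(y)\text{ for all }0\le s\le j-4k\}.$$
2. On the next $m_1+\rho k$ symbols, evaluate the function of Lemma 5 for the set $F_j$ of $k_1$-bit words absent from $u[j-4k:j+z)$.

The test accepts if it completes all the anchors and the sum of the evaluations is at most $\gamma L/z$.

**Lemma 15.**

1. *If $u$ is regular, the test accepts a trace of $u$ with probability $1-o_k(1)$.*
2. *For any source, the probability that the test accepts while the source segment it has consumed has LCS less than $(1-32\gamma)L$ with $u$ is at most $e^{-\sqrt L}$.*

*Proof.* For part 1, the definition of an anchor gives $Q_{u,j}(E_j)\ge1-Le^{-ck}$, and $Q_{u,s}(E_j)\le e^{-ck}$ for $s\le j-4k$. By a union bound and (1), with probability $1-o_k(1)$ the following holds successively for all anchors. Step 1 ends at a source position in $[j-4k,j+3k]$, and step 2 ends before $j+z$.

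From such a position, the conditional mean in step 2 is at most $\gamma/5$. The reason is that words of $F_j$ start only where $\omega_{m_1}$ is exponentially small. Azuma's inequality, with $L\ge B^{10}$, now gives acceptance with probability $1-o_k(1)$.

For part 2, call an execution of step 2 *dirty* if a word of $F_j$ starts within the next $z-21k$ source positions. Every execution has conditional mean at least $-\gamma/10$. A dirty one has conditional mean at least $1/2-\gamma/10$.

By Azuma's inequality, except with probability $\exp(-\Omega(\gamma^2L/(zB^2)))$, acceptance implies that the conditional means sum to at most $2\gamma L/z$. There are then at most $5\gamma L/z$ dirty executions.

Each execution consumes fewer than $z-21k$ source symbols with conditional probability $o_k(1)$. Except with probability $\exp(-\Omega(\gamma^2L/z))$, at most $\gamma L/z$ executions do so. The two exceptional probabilities sum to at most $e^{-\sqrt L}$.

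Consider any of the remaining executions, of which there are at least $(1-7\gamma)L/z$. All the $k_1$-bit words in its first $z-21k$ source symbols occur in $u[j-4k:j+z)$. By condition 2, consecutive words occur at consecutive positions, so this entire segment is a subword of $u[j-4k:j+z)$. After its first $4k$ symbols are dropped, it lies in $u[j:j+z)$.

These segments are disjoint and in order in both strings. They give a common subsequence of length at least
$$(1-7\gamma)(1-25\gamma)L\ge(1-32\gamma)L.\qquad∎$$

### 7.4 Proof of Theorem 3

Divide a candidate $\widehat x\in\{0,1\}^n$ into blocks of length $L$, ignoring the remainder. Say that a trace *certifies* $\widehat x$ if it can be cut into consecutive pieces, one for each block, such that all but a $2\gamma$ fraction of the block tests accept their pieces. Take $M=\lceil4\sqrt L/\gamma\rceil$ traces, and output any candidate that they all certify.

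**The true string is certified.** By Claim 14 and Markov's inequality, with probability at least $1-\gamma$ all but a $\gamma$ fraction of the blocks of $\mathbf x$ are regular. For the true cuts, their tests accept independently, each with probability at least $1-\gamma/2$. Hence all $M$ traces certify $\mathbf x$ except with a further probability $e^{-\Omega(n)}$.

**No distant string is certified.** Fix the source $x$ and a candidate with $|\mathsf{LCS}(\widehat x,x)|<(1-40\gamma)n$. Fix also the trace times at which the cuts are made. The block tests consume disjoint source segments, in order. Certification therefore requires the event in Lemma 15(2) to occur for at least a $\gamma$ fraction of the blocks.

For each block, this event has conditional probability at most $e^{-\sqrt L}$ given the preceding pieces. Here we may pad $x$ with zeros to make its trace infinite. There are $2^{O(n\log L/L)}$ choices of the cuts and the set of blocks. One trace thus certifies $\widehat x$ with probability at most
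$$2^{O(n\log L/L)}\,e^{-\Omega(1)\cdot 0}\,\exp\big(-\gamma\lfloor n/L\rfloor\sqrt L\big)\le\exp\big(-\gamma n/(2\sqrt L)\big).$$
All $M$ traces do so with probability at most $e^{-2n}$. A union bound over the $2^n$ candidates proves the theorem. ∎
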